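\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dt}{\Delta t}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\s}{\mathfrak s}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\title[Convergence through shocks]{Convergence through shocks of a semi-Lagrangian scheme for the BGK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The implicit semi-Lagrangian scheme for the BGK model is used to compute flows with shocks at time steps much larger than the Knudsen number, but its published convergence theory concerns smooth solutions at a fixed Knudsen number. We prove that, for plane flows with initial data of small total variation, the scheme converges in the fluid regime to the entropy solution of the full compressible Euler equations, with an explicit rate in a weighted $L^1$ norm. The scheme is not modified, and nothing is assumed about the numerical solution or about the wave pattern of the exact one.
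\end{abstract}
\maketitle
\tableofcontents

\section{\bf Introduction}
Plane flows of a monatomic gas are described, from the rarefied to the fluid regime, by the BGK model
\begin{equation}\label{bgk}
\partial_tf+v_1\partial_xf=\frac1\kappa\big(\M(U)-f\big),\qquad (x,v)\in\mathbb T\times\R^d .
\end{equation}
Here $\mathbb T=\R/\mathbb Z$, $d\ge1$, $\kappa$ is the Knudsen number, and $f$ is even in $v_2,\dots,v_d$. With $\psi(v)=(1,v_1,|v|^2)$, the conserved fields and the local Maxwellian are
\[
U=\int\psi f\,dv=\big(\rho,\ \rho\mathsf u,\ \rho(\mathsf u^2+dT)\big),\qquad
\M(U)=\frac{\rho}{(2\pi T)^{d/2}}e^{-|v-\mathsf u\mathbf e_1|^2/2T}.
\]
As $\kappa\to0$ one formally obtains the Euler equations with adiabatic exponent $(d+2)/d$, together with their entropy inequality:
\begin{equation}\label{euler}
U_t+F(U)_x=0,\qquad \eta(U)_t+\eta_1(U)_x\le0,
\end{equation}
where $F=\int v_1\psi\M\,dv$, $\eta=\int(\M\log\M-\M)\,dv$ and $\eta_1=\mathsf u\eta$.

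The semi-Lagrangian scheme of \cite{RF,RSY} is designed so that neither $\kappa$ nor a CFL condition restricts the time step. Russo, Santagati and Yun \cite{RSY} proved that it converges to smooth solutions of \eqref{bgk}; see \cite{RY,CPY} for related models and schemes. Their constants grow exponentially as $\kappa+\dt\to0$. The estimate therefore says nothing about the typical application, in which $\kappa\ll\dt$ and the flow contains shocks. Convergence in that situation is not automatic: the scheme is not exactly conservative, and wrong shock speeds have been observed on coarse velocity grids \cite{BCRY}.

For $\kappa\ll\dt$ the method is a fully discrete scheme for \eqref{euler}, of the transport--projection type studied in \cite{Br,Pe}. For systems with data of small total variation, convergence is known for the Glimm scheme and front tracking \cite{Gl,Bbook}, for artificial viscosity \cite{BB}, and for the semidiscrete upwind scheme \cite{Bi}. The inviscid limit of the barotropic Navier--Stokes equations was treated in \cite{CKV}, and the limit from the Boltzmann equation to Riemann solutions in \cite{CKK}. The fully discrete case is a long-standing problem, described in the introduction of \cite{BCS}. Results are available for $2\times2$ systems by compensated compactness \cite{DCL} and for systems with straight-line fields \cite{BJ}. In general, the total variation of a numerical solution can become arbitrarily large \cite{BBJ}.

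In this paper we show that the scheme of \cite{RSY} converges to the entropy solution of \eqref{euler} for all data of small total variation. We know of no published result of this kind for the full Euler system and a fully discrete scheme that does not solve Riemann problems.

We do not bound the total variation of the numerical solution. Instead we write that solution as a function of small variation plus a remainder which is small in $L^2$ on the scale of a shock layer. The first part is made of positive wave densities, each moving like a viscous pressureless gas. Its variation stays small under any small smooth perturbation of the wave speeds whose derivatives are square integrable. We use this freedom to steer the waves, point by point, towards the numerical solution. The steering damps exactly those components of the remainder that compression would amplify.

The decomposition of the gradient along travelling waves from a centre manifold is an idea of Bianchini and Bressan \cite{BB}. Centre manifolds for discrete profiles go back to \cite{MR}. The remainder is measured by relative entropy \cite{Da}, and the steering is a distributed version of the shock shifts of \cite{KV,CKV}. Transversal waves are handled by an interaction functional in the manner of Glimm and Bony \cite{Gl,Bo}.

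Section 2 describes the scheme, and Section 3 collects what we need about entropy solutions. The main result is stated in Section 4. Section 5 constructs and estimates the waves, and Section 6 shows that they solve the scheme up to controlled errors. In Section 7 we estimate the remainder and prove the theorem.

\section{\bf Description of the numerical scheme}
Let $t_n=n\dt\le T_f$, let $\Delta x\,\mathbb Z$ be a grid on $\mathbb T$, and let the velocities $v_j$ run over $\Delta v\,\mathbb Z^d\cap[-v_{\max},v_{\max}]^d$. We write $\av{g}=\sum_jg(v_j)\Delta v^d$. Linear interpolation at the foot of the characteristic is the operator
\[
(\T g)(x,v)=\int g(x-y,v)\,\nu_v(dy),
\]
where $\nu_v$ is the probability measure with mean $v_1\dt$ carried by the two neighbouring points of $\Delta x\,\mathbb Z$. The scheme is
\begin{equation}\label{scheme}
U^n=\av{\psi\,\T f^n},\qquad f^{n+1}=\theta\,\T f^n+(1-\theta)\M(U^n),\qquad\theta=\frac{\kappa}{\kappa+\dt}.
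\end{equation}
We extend grid functions to be constant on the cells in $x$, so that \eqref{scheme} holds for every $x$.

\subsection{\bf Notation}
\begin{itemize}
\item $U_*$ is a fixed state with positive density and temperature. The components of a state are numbered $0,1,2$.
\item $A=DF$. The eigenvalues of $A(U_*)$ are $\lambda_1<\lambda_2<\lambda_3$. The right eigenvectors $r_i$ have density component $1$, and the left ones satisfy $\ell_i\cdot r_j=\delta_{ij}$.
\item $B_0=\int\psi\otimes\psi\,\M(U_*)\,dv$. We recall that $\log\M(U)=\nabla\eta(U)\cdot\psi$ and $\nabla^2\eta(U_*)=B_0^{-1}$.
\item $C$, $c$ and the constants in $O(\cdot)$ depend only on $d,U_*,T_f$, unless stated otherwise.
\item $\|\cdot\|$ is the $L^2$ norm in $x$, $\iint$ is the integral in $(t,x)$, and $\boldsymbol\delta$ is the Dirac mass. For functions of $(t,x)$, $\nabla=(\partial_t,\partial_x)$.
\end{itemize}

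\section{\bf Existence and uniqueness of entropy solutions}
For states $U^\pm$ near $U_*$ and $\sigma\in\R$, let $\Delta(U^-,U^+,\sigma)$ be the $L^1$ distance at time $1$ between the solution of the Riemann problem and the single jump from $U^-$ to $U^+$ moving with speed $\sigma$.

The next theorem is taken from \cite{Bbook}. Part (1) is in Chapters 7 and 8 there, and part (2) is the error formula of Theorem 2.9 combined with the local estimates of Theorem 9.2. These results are stated on the line, and carry over to $\mathbb T\times[0,T_f]$ by finite speed of propagation. For uniqueness among all entropy solutions of small variation, see \cite{BG}.

\begin{theorem}\label{sg}
For $\|U_0-U_*\|_\infty+\TV U_0$ small, \eqref{euler} generates a semigroup of entropy solutions $\mathsf S_tU_0$, $0\le t\le T_f$, with the following properties.

(1) $\TV\mathsf S_tU_0\le C\TV U_0$, and $\|\mathsf S_tU_0-\mathsf S_sU_0'\|_{L^1}\le C(|t-s|+\|U_0-U_0'\|_{L^1})$.

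(2) Let $V$ be close to $U_*$, of small variation, and Lipschitz apart from jumps along finitely many lines with speeds $\sigma_k$. Then
\[
\|V(t)-\mathsf S_{t-s}V(s)\|_{L^1}\le C\int_s^t\Big(\int|V_t+F(V)_x|\,dx+\sum_k\Delta(V_k^-,V_k^+,\sigma_k)\Big)dt',
\]
where the inner integral is taken away from the jumps.
\end{theorem}

\begin{lemma}\label{jump}
Let $U^\pm$ be near $U_*$ and $\sigma$ near $\lambda_i$. If $|[F]-\sigma[U]|\le\varepsilon$ and $[\eta_1]-\sigma[\eta]\le\varepsilon$, then $\Delta\le C(\varepsilon+\varepsilon^{1/3}|[U]|)$.
\end{lemma}
\begin{proof}
We may assume that $\varepsilon$ is small. Write $[F]=\bar A[U]$ with the averaged Jacobian, and expand $[U]$ in its eigenvectors. The two components with $j\ne i$ are $O(\varepsilon)$, and so is $|\sigma-\bar\lambda_i||[U]|$. The vanishing of those two components is a nondegenerate pair of equations for the $i$-th Hugoniot curve. Hence we can move $U^+$ onto that curve and replace $\sigma$ by the Rankine--Hugoniot speed, changing $U^+$, $\Delta$ and $[\eta_1]-\sigma[\eta]$ by $O(\varepsilon)$. If the new jump is admissible, its $\Delta$ is zero. Otherwise it is a rarefaction shock of some strength $s$, for which $[\eta_1]-\sigma[\eta]\ge cs^3$ and $\Delta\le Cs^2$.
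\end{proof}

\section{\bf Main result}
\begin{theorem}\label{main}
There are $\delta_*,C>0$, depending only on $d,U_*,T_f$, such that the following holds for $0<\delta\le\delta_*$. Suppose that $f^0\ge0$ satisfies
\begin{equation}\label{data}
\big\|\av{\psi f^0}-U_*\big\|_\infty+\av{(1+|v|)^3\TV_xf^0}\le\delta,
\end{equation}
and that
\begin{equation}\label{mesh}
\dt\le\delta,\qquad0\le\kappa\le\dt^2,\qquad\dt^{1/2}\Delta v\le\Delta x\le\dt^{3/2},\qquad v_{\max}\ge|\log\dt|.
\end{equation}
Then the scheme \eqref{scheme} is well defined for $t_n\le T_f$, and there is a function $\omega(t,x)$ with
\begin{equation}\label{stab}
\|U^n-U_*\|_\infty\le C\sqrt\delta,\qquad\TV\omega(t)\le C\delta,\qquad\|U^n-\omega(t_n)\|\le C\sqrt{\delta\dt}.
\end{equation}
Moreover, for any $U_0$ with $\|U_0-U_*\|_\infty+\TV U_0\le\delta_*$ and $0<t_n\le T_f$,
\begin{equation}\label{rate}
\av{(1+|v|^2)\,\|f^n-\M(\mathsf S_{t_n}U_0)\|_{L^1_x}}\le C\Big(\dt^{1/66}+\big\|\av{\psi f^0}-U_0\big\|_{L^1}\Big).
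\end{equation}
\end{theorem}

\begin{remark}
1. If $f^0$ is obtained by sampling $\M(U_0)$, with $U_0-U_*$ small enough in $BV$, then \eqref{data} holds and the last term of \eqref{rate} is $O(\dt)$. Data far from equilibrium are also allowed. The exact solution may contain infinitely many interacting shocks and contact discontinuities.

2. Condition \eqref{mesh} includes the meshes $\Delta x=\Delta v=\dt^{1+m}$ of \cite{RSY} for all $m\ge1/2$. As in \cite{RSY}, the CFL number tends to infinity.

3. Total variation is invariant under dilations. Hence data equal to $U_*$ outside a bounded interval can be followed for an arbitrarily long time, on a large enough torus, with one and the same $\delta_*$.

4. We do not expect the exponent $1/66$ to be sharp. Fixed CFL numbers and the range $\kappa\gg\dt^2$ are not covered.
\end{remark}

By \eqref{mesh} we have $\theta\le\dt$ and $\Delta v\le\dt$. Hence, for $U$ near $U_*$,
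\begin{equation}\label{quad}
\av{\psi\M(U)}=U+O(\dt^2),\qquad\av{v_1\psi\M(U)}=F(U)+O(\dt^2).
\end{equation}

\section{\bf Basic estimates}
Let $\tau>0$ be a small number, to be fixed in Proposition \ref{ref}. From now on we dilate $t$ and $x$ by the factor $L=\tau/\dt\ge1$. The torus then has length $L$, the time levels are $t_n=n\tau\le T_fL$, and the mesh size is $\varsigma=L\Delta x$. The symbol $\dt$ keeps its original value, and \eqref{mesh} gives
\begin{equation}\label{mesh2}
\varsigma\le\dt^{1/2},\qquad\tau\Delta v\le\dt^{1/2}\varsigma.
\end{equation}
The estimates of Theorem \ref{sg} are unchanged by the dilation.

\begin{lemma}\label{inter}
Let $c_1\ne c_2$ be two of the $\lambda_i$. Suppose that $a_1,a_2\ge0$ satisfy, on a time interval of length at most $T_fL$,
\[
\partial_ta_k+\partial_x(c_ka_k+G_k)=s_k,\qquad|G_k|\le\tfrac14|c_1-c_2|a_k+G_k',\qquad G_k'\ge0.
\]
Put $n_k=\sup_t\int a_k+\iint(|s_k|+G_k'/L)$. Then
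\[
\iint a_1a_2\le Cn_1n_2+C\iint(G_1'a_2+G_2'a_1).
\]
\end{lemma}
\begin{proof}
Let $k_L$ be the periodic sawtooth function with $k_L'=\boldsymbol\delta-1/L$ and $|k_L|\le\frac12$. The time derivative of $\int\!\!\int k_L(x-y)a_1(x)a_2(y)\,dx\,dy$ equals $\int[(c_1-c_2)a_1a_2+G_1a_2-G_2a_1]\,dx$, plus terms coming from $1/L$ and from the $s_k$. The time integral of these terms is $O(n_1n_2)$, and so is the functional itself.
\end{proof}

\subsection{\bf Travelling waves}
In this subsection we fix a family $i$ and write $\lambda,r,\ell$ for $\lambda_i,r_i,\ell_i$. The next lemma allows us to describe every profile by a straight segment in the state space.

\begin{lemma}\label{lines}
There is a smooth family of straight lines $\Lambda(\mathbf c,\sigma)\subset\R^3$ such that $U\in\Lambda(F(U)-\sigma U,\sigma)$ for all $(U,\sigma)$ near $(U_*,\lambda)$. The line corresponding to $(U_*,\lambda)$ has direction $r$.
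\end{lemma}
\begin{proof}
A Galilean transformation acts linearly on $U$ and $\mathbf c$, so we may work in the frame moving with speed $\sigma$. There the equation $F(U)=\mathbf c=(c_0,c_1,c_2)$ gives
\[
U_1=c_0,\qquad U_2=dc_1-(d-1)c_0\mathsf u,\qquad c_2=(d+2)c_1\mathsf u-(d+1)c_0\mathsf u^2.
\]
For $i=2$, both $c_0$ and $\mathsf u$ are small, and the last equation determines $\mathsf u$ as a smooth function of $\mathbf c$. For $i=1,3$ we have $c_0\ne0$, and division by $\mathsf u=c_0/\rho$ gives $(d+1)c_0\mathsf u=(d+2)c_1-c_2\rho/c_0$. In both cases $U_1$ and $U_2$ are affine functions of $\rho$ with coefficients smooth in $\mathbf c$. This defines $\Lambda$. Finally, $F(U)-\lambda U$ is stationary at $U_*$ in the direction $r$, so $r$ is tangent to the line.
\end{proof}

Expand $\M(U)$ to first order at $U_*$, and multiply the remainder by a smooth cut-off to a small ball around $U_*$. The resulting function $\M^\sharp(U)$ is defined on $\R^3$, has moments $U$, and equals $\M(U)$ near $U_*$. Its derivatives in $U$ have uniform Gaussian bounds. Put
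\[
(\mathcal P_\tau W)(y)=\int\psi(v)\,\M^\sharp\big(W(y-\tau v_1)\big)(v)\,dv.
\]
From here on, the letter $\pi$ denotes a variable, namely the slope of the density.

\begin{proposition}\label{tw}
For $\s=(\omega,\pi,\sigma)$ near $\s_*=(U_*,0,\lambda)$ there are profiles $W(y)=\omega+G(\s;y)$ with $\mathcal P_1W=W(\cdot-\sigma)$, and $C^3$ functions $R^\circ(\s),H(\s)\in\R^3$ and $\xi^\circ(\s)\in\R$, such that
\begin{gather}
|G|+|G_\omega|+|G_\sigma|+|G_y|\le C|\pi|e^{|y|},\qquad|G_\pi|\le Ce^{|y|},\label{Gb}\\
G_y=\pi R^\circ+\pi G_\omega R^\circ+\pi\xi^\circ G_\pi,\label{inv}\\
\big(\sigma-A(\omega)-\pi H_\omega\big)R^\circ=(H+\pi H_\pi)\,\xi^\circ.\label{clo}
\end{gather}
Here $R^\circ_0=1$, $R^\circ(\s_*)=r$ and $\xi^\circ(\s_*)=0$. The vector $H_*=H(\s_*)$ satisfies $\ell\cdot H_*=-\mu<0$.
\end{proposition}
\begin{proof}
We use the centre manifold construction for convolution equations; compare \cite{FS}. Let $C_\beta$ be the space of continuous functions which are $O(e^{\beta|y|})$. Write the equation $W=(\mathcal P_1W)(\cdot+\sigma)$ as $\mathcal LV=\mathcal F_\sigma(V)$, where $V=W-U_*$ and $\mathcal L$ is the linearization at $(U_*,\lambda)$. The symbol of $\mathcal L$ is $B(\zeta)B_0^{-1}$, with
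\[
B(\zeta)=\int\big(1-e^{-\zeta(v_1-\lambda)}\big)\psi\otimes\psi\,\M(U_*)\,dv=\zeta B_1-\tfrac12\zeta^2B_2+O(\zeta^3).
\]
The matrix $B_2$ is positive definite. The matrix $B_1=(A(U_*)-\lambda)B_0$ is symmetric, and its kernel is spanned by $\ell$. Hence
\begin{equation}\label{B0}
B_0^{-1}r=\ell/(\ell\cdot B_0\ell),
\end{equation}
and $\det B$ has a zero of order exactly four at $0$. For imaginary $\zeta\neq0$ the Hermitian part of $B(\zeta)$ is positive definite, and $B(\zeta)-B_0$ decays rapidly in vertical strips. So $\det B$ has no other zero in some strip $|\operatorname{Re}\zeta|\le6\beta\le1$.

Shifting the contour gives a fundamental solution of $\mathcal L$ which is the sum of $\boldsymbol\delta$, a function that is $O(e^{-6\beta|y|})$, and a polynomial on $y>0$. We apply the polynomial part by integration from $0$. This gives a right inverse of $\mathcal L$, bounded on $C_{\beta'}$ for $\beta\le\beta'\le5\beta$. The kernel of $\mathcal L$ on these spaces has dimension four, and consists of the functions $V^0=a+a'yr$ with $a\in\R^3$, $a'\in\R$.

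If the cut-off radius and $|\sigma-\lambda|$ are small, the map $V\mapsto V^0+\mathcal L^{-1}\mathcal F_\sigma(V)$ is a contraction on all these spaces. Its fixed points are exactly the profiles in $C_\beta$. They therefore include the constants and form a translation invariant set. The operator $\mathcal F_\sigma$ is an integral of superposition operators with bounded derivatives against smooth Gaussian kernels. By the theorem on contractions on a scale of Banach spaces \cite{VG}, the fixed point is a $C^4$ function of $(V^0,\sigma)$ with values in $C_{5\beta}$. The same holds for its $y$-derivatives, which can be put on the kernels.

For a profile $W$, the vector
\[
\mathbf c=\int_0^1\!\!\int(v_1-\sigma)\,\psi\,\M^\sharp\big(W(y-s(v_1-\sigma))\big)\,dv\,ds
\]
is independent of $y$, because its derivative is $W(y)-(\mathcal P_1W)(y+\sigma)$. For a constant profile, $\mathbf c=F(W)-\sigma W$. Let $\omega(y)$ be the point of $\Lambda(\mathbf c,\sigma)$ with density $W_0(y)$, and let $R^\circ$ be the direction of this line, normalized by $R^\circ_0=1$. Put $\pi=W_0'$ and $\mathbf n=\mathbf c+\sigma\omega-F(\omega)$. Near $y=0$ we have
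\begin{equation}\label{ode}
\omega'=\pi R^\circ,\qquad\mathbf n'=\pi(\sigma-A(\omega))R^\circ.
\end{equation}

By Lemma \ref{lines}, constant profiles have $\omega=W$, $\pi=0$ and $\mathbf n=0$. The kernel element $yr$ has $\pi=1$. So $\s=(\omega(0),\pi(0),\sigma)$ are local coordinates on the set of profiles, and $\pi=0$ singles out the constants. This gives \eqref{Gb}, and shows that $\mathbf n=\pi H(\s)$ and $\pi'=\pi\xi^\circ(\s)$ with $H,\xi^\circ\in C^3$. Differentiating the translation of profiles gives \eqref{inv}, and \eqref{clo} is the second equation in \eqref{ode}. Finally, linearizing $\mathbf n$ in the direction $yr$ gives $\ell\cdot H_*=-\frac12\ell\cdot B_2B_0^{-1}r$, which is negative by \eqref{B0}. Then $\xi^\circ(\s_*)=0$ follows from \eqref{clo}.
\end{proof}

To pass to the time step $\tau$, we replace $G,R^\circ,H,\xi^\circ$ by
\[
G(\omega,\tau\pi,\sigma;y/\tau),\quad R^\circ(\omega,\tau\pi,\sigma),\quad\tau H(\omega,\tau\pi,\sigma),\quad\tau^{-1}\xi^\circ(\omega,\tau\pi,\sigma),
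\]
keeping the same names. The constants $H_*$ and $\mu$ are not changed. Now $\mathcal P_\tau W=W(\cdot-\sigma\tau)$, and \eqref{inv} and \eqref{clo} hold as written.

\subsection{\bf The wave system}
A \emph{species} is a pair $(i,\iota)$ with $i\in\{1,2,3\}$ and $\iota=\pm1$. The unknowns are one state $\omega(t,x)\in\R^3$ and, for each species, a density $p>0$ and a vector $h\in\R^3$. Each species also has a given \emph{steering velocity} $m(t,x)$. We omit the species index, and $\sum$ runs over the six species. Put
\[
\pi=\iota p,\qquad\xi=p_x/p,\qquad P=\sum p,\qquad P'=P-p,
\]
and let $p^\dagger$ be the density of the species $(i,-\iota)$. We use the kernels $K=\frac12e^{-|x|}$ and $\Gamma=\frac1{16}e^{-|x|/8}$, and the kernel $\Theta=O(\Gamma)$ with $\Theta'=\Gamma*K-\boldsymbol\delta$. Note that $K-K''=\boldsymbol\delta$.

In imitation of \eqref{ode}, the speed and direction $q=(\sigma,R)$ of a species are defined by
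\begin{equation}\label{defq}
\mathcal C(\omega,q):=(\sigma-A(\omega))R=(ph)_x/p,\qquad R_0=1.
\end{equation}
When the right side is small, this has a unique solution near $(\lambda,r)$, because $\mathcal C_q$ is invertible there. Next we set
\begin{gather*}
\bar q=(Y,Z)=K*q,\qquad e=(|\bar q_x|^2+|\bar q_{xx}|^2)^{1/2},\qquad X=Y+m,\qquad D=\partial_t+X\partial_x,\\
b=\omega_x-\sum\pi R,\qquad\omega^\flat=K*\omega-Z\,(K'*\pi),\qquad z=h-H(\omega^\flat,\pi,Y),\\
\Phi=(\Phi^\sigma,\Phi^R)=-\mathcal C_q(\omega,\bar q)^{-1}\,p\,(z+hX_x),\\
S=\Gamma*\big[(\iota\,\ell\cdot K*b)_++\tau^{-1/2}pe^2\big],\qquad Q=S-\delta^{-1/2}pp^\dagger.
\end{gather*}
Observe that $|q-\bar q|=|\bar q_{xx}|\le e$. The wave system is
\begin{equation}\label{sys}
p_t+(Xp)_x=Q,\qquad Dh=-z,\qquad\omega_t=\sum\iota\big(\Phi^R-XpR\big)+\Theta*b.
\end{equation}
On a single travelling wave with $m=0$, the quantities $e,z,b,\Phi,Q$ vanish and $\omega^\flat=\omega$. The first term of $S$ turns the error $b$ into new waves, and the second keeps the tails of $p$ from steepening. The last term of $Q$ cancels waves of opposite signs. We use $\omega^\flat$ in place of $\omega$ to avoid a loss of derivatives.

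Fix a smooth compactly supported mollifier $\varphi$. The initial data are
\[
\omega=\Gamma*\varphi*U^0,\qquad p=\Gamma*(\iota\,\ell\cdot\varphi'*U^0)_++\delta/L,\qquad h=\tau H_*.
\]
By \eqref{data}, at $t=0$ we have $|\xi|\le\frac18$, $\int P\le C\delta$, $|\omega-U_*|\le C\delta$ and $|b|\le CP$.

To state the estimates, we evaluate $R^\circ$ and $\xi^\circ$ at $\s=(\omega,\pi,Y)$ and put
\begin{gather*}
\varpi=|R-R^\circ|+\tau|\xi-\xi^\circ|,\qquad\bar z=(|z|^2+|z_x|^2)^{1/2},\qquad\bar m=|m_t|+|m_x|+|m_{xx}|,\\
\bar b=|b|+\Gamma*|b|,\qquad\bar Q=S+\delta^{-1/2}pp^\dagger,\qquad\K g=g+K*g.
\end{gather*}

\begin{proposition}\label{ref}
Fix $\tau$ small enough, and let $\delta$ be small depending on $\tau$. On an interval $[0,t_*]$ with $t_*\le T_fL$, let $m$ be Lipschitz in $t$ with values in $C^3$, and suppose that
\begin{equation}\label{mhyp}
\|m\|_\infty+\|\bar m\|_\infty+\|\bar m\|_{L^2_{t,x}}\le\delta^{1/4}.
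\end{equation}
Then \eqref{sys} has a unique solution on $[0,t_*]$, and
\[
|\xi|\le\tfrac12,\qquad D\log p\ge-C,\qquad q=(\lambda,r)+O(\tau),\qquad h=\tau H_*+O(\tau^2).
\]
There are functions $\mathfrak a,J\ge0$ such that, with $E=\sqrt P\,\mathfrak a+J$,
\begin{gather}
\|\omega-U_*\|_\infty+\sup_t\|P+J\|_{L^1\cap L^\infty}+\iint(\mathfrak a^2+J)\le C_\tau\delta,\label{glob}\\
\begin{gathered}
\bar Q+pP'+\bar b+|b_t|\le J,\qquad p|Y_t|\le C(P+J),\\
p\,(e+\bar z+\varpi+\bar m+|Y_t|)\le CE.
\end{gathered}\label{dom}
\end{gather}
\end{proposition}

\begin{proof}
In this proof $C$ is independent of $\tau$, and $o(1)$ denotes a quantity that tends to $0$ with $\delta$ for fixed $\tau$.

\emph{Step 0: local solution.} If $(p,h,\omega)\in C^2\times C^2\times C^1$, then $X\in C^3$, and the right sides of \eqref{sys} lie in $C^2\times C^2\times C^1$. The right sides are locally Lipschitz in the norm of $C^1\times C^1\times C^0$, and so is $X$ as an element of $C^2$. Indeed, $\omega_x$ enters only through $K*b$ and $\Theta*b$. Iteration along characteristics therefore gives a unique local solution. The equations for $p_{xx},h_{xx},\omega_x$ are linear in these quantities. So the solution continues as long as
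\begin{equation}\label{boot}
\mathfrak m\le\delta^{3/4},\qquad|\xi|\le\tfrac12,\qquad|\omega-U_*|+|b|\le\delta^{1/2},\qquad|h-\tau H_*|+|h_x|\le\tau,
\end{equation}
where $\mathfrak m(t)=\int P(0,x)\,dx+\sum\int_0^t\!\int S$. We assume \eqref{boot} and show that all four inequalities are strict.

From \eqref{boot} and \eqref{sys} we get $\int P\le\mathfrak m$, $P\le C\mathfrak m$, $D\log p\ge-C$, $|Q|+|Q_x|\le C\bar Q$ and $\sum\iint\bar Q\le2\mathfrak m$. Since $p(x)\le e^{|x-y|/2}p(y)$, we have $\K p\le Cp$, and $\K$ is bounded on $L^1(p\,dx)$ and on $L^2(p\,dx)$. We write $\|\cdot\|_p$ for the norm of the latter space.

\emph{Step 1: pointwise bounds.} By \eqref{defq}, the quantities $q-(\lambda,r)$, $e$, $X-\lambda$, $X_x$ and $X_{xx}$ are $O(\tau)$. Hence $H(\omega^\flat,\pi,Y)-\tau H_*$ and its $x$-derivative are $O(\tau^2)$. The equations $Dh=H-h$ and $Dh_x=\partial_xH-(1+X_x)h_x$ then give
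\begin{equation}\label{pt}
|h-\tau H_*|+|h_x|+\bar z\le C\tau^2,\qquad\sigma=\lambda-\mu\tau\xi+O(\tau^2).
\end{equation}

Suppose that $\xi$ reaches $\frac12$ for the first time at $(t,x)$, so that $D\xi\ge0$ there. The case $\xi=-\frac12$ is symmetric. Let $\mathsf d=K*(\frac12-\xi)(x)\ge0$. By \eqref{pt}, at this point $Y_{xx}=\mu\tau\mathsf d+O(\tau^2)$ and $|Y_x|\le\mu\tau\mathsf d+O(\tau^2)$. Also $|S_x|\le S/8$. Therefore
\begin{equation}\label{mp}
D\xi=-X_{xx}-\xi X_x+(Q/p)_x\le-\tfrac12\mu\tau\mathsf d-\tfrac38S/p+C\tau^2.
\end{equation}
If $\mathsf d\ge\frac1{16}$, the right side is negative, which is a contradiction.

If $\mathsf d<\frac1{16}$, put $a=(\lambda-Y)/(\mu\tau)$, $g=(a-\frac14)_+$ and $\phi(y)=\Gamma(y-x)p(y)$. Then $|a|\le C$, $|a'|\le Ce/\tau\le C$ and $\xi=a+O(\tau+e/\tau)$. Since $\phi'\ge(\xi-\frac18)\phi$,
\[
0=\int_\R(\phi g^2)'\,dy\ge\int_\R\phi\Big(\frac{g^2}{16}-\frac{Cge}{\tau}\Big)dy,
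\]
and so $\int\phi g^2\le C\tau^{-2}\int\phi e^2$. Moreover $a(x)\ge\frac38$, so $\int\phi g^2\ge cp(x)$. It follows that $S(x)\ge\tau^{-1/2}\int\phi e^2\ge c\tau^{3/2}p(x)$. The right side of \eqref{mp} is again negative. Thus $|\xi|<\frac12$.

\emph{Step 2: the momentum equation.} Put $j=\tau\bar Q/p+P'+\bar b$. We claim that
\begin{equation}\label{mom}
p\,Dq=\Phi_x+O\big(e(|\Phi|+|\Phi_x|)+pj\big).
\end{equation}
Let $\Psi=\mathcal C_q(\omega,\bar q)\Phi=\Phi^\sigma Z+(Y-A(\omega))\Phi^R$. By \eqref{sys}, $D(ph)=\Psi+hQ$. Applying $pD$ to \eqref{defq}, we find
\[
\mathcal C_q(\omega,q)\,pDq-pF''(\omega)(D\omega,R)=\Psi_x+(hQ)_x-\mathcal CQ=\Psi_x+O(\tau\bar Q).
\]
On the other hand,
\[
\Psi_x=\mathcal C_q(\omega,\bar q)\Phi_x-F''(\omega)(\omega_x,\Phi^R)+O(e|\Phi|).
\]
Every species satisfies $|\Phi|\le Cp$, so that
\begin{equation}\label{Dom}
D\omega=\iota\Phi^R+O(P'+\bar b),\qquad\omega_x=\pi R+O(P'+\bar b).
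\end{equation}
Up to $O(pj)$, both terms containing $F''$ are thus equal to $-\pi F''(\omega)(\Phi^R,R)$, and they cancel. This proves \eqref{mom}. Because of this cancellation, the error caused by the species itself is quadratic in its distance from a travelling wave.

The first row of $\mathcal C_q(\omega,\bar q)^{-1}$ is $\ell+O(\tau)$ in $C^1$. With \eqref{pt} this gives
\begin{equation}\label{Phi}
\begin{gathered}
|\Phi|+|\Phi_x|\le Cp(\tau e+\bar z+\bar m),\\
\Phi^\sigma=\mu\tau pY_x+\Phi',\qquad|\Phi'|+|\Phi'_x|\le Cp(\tau^2e+\bar z+\bar m).
\end{gathered}
\end{equation}

We next show that each of the functions $g=\bar q,\ \pi,\ \omega^\flat$ satisfies
\begin{equation}\label{Dg}
|Dg|+|(Dg)_x|\le C\K(\tau e+\bar z+\bar m+j).
\end{equation}
For $g=\bar q$, put $\hat X=X-\lambda=O(\tau)$. Since $q=\bar q-\bar q_{xx}$,
\[
D\bar q=\hat X\bar q_x+K*\big(Dq-\hat X\bar q_x-X_x\bar q_{xx}\big)+K'*(\hat X\bar q_{xx}),
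\]
and \eqref{Dg} follows from \eqref{mom} and \eqref{Phi}. For $g=\pi$, we use $Dp=Q-pX_x$ and $p=o(1)$. For $g=\omega^\flat$, we have at the point $x$
\[
D\omega^\flat=K*\big(\omega_t+X(x)\omega_x\big)-Z\,K'*\big(\pi_t+X(x)\pi_x\big)-(DZ)\,K'*\pi.
\]
Replacing $X(x)$ by $X$ inside the convolutions costs $o(1)\K|X_x|$, because $\omega_x$ and $\pi_x$ are $o(1)$. We then apply \eqref{Dom} and the two cases already treated. The $x$-derivative has the same structure with $K',K''$ in place of $K,K'$, apart from terms $o(1)|X_x|$ and terms already estimated.

\emph{Step 3: distance from the travelling waves.} We have $\omega-\omega^\flat=-K'*(\omega_x-Z(x)\pi)$ at the point $x$. By \eqref{Dom},
\[
|\omega-\omega^\flat|+|(\omega-\omega^\flat)_x|\le o(1)\K e+C\K(P'+\bar b).
\]
Insert $h=H(\omega^\flat,\pi,Y)+z$ into \eqref{defq}, replace $\omega^\flat$ by $\omega$, and subtract \eqref{clo} at $\s$. With $e_Y=(Y_x^2+Y_{xx}^2)^{1/2}$, we obtain
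\[
\big|(Y-A(\omega)-\pi H_\omega)(R-R^\circ)-(H+\pi H_\pi)(\xi-\xi^\circ)\big|\le C(e_Y+\bar z)+o(1)\K e+C\K(P'+\bar b).
\]
The map $(\dot R,\dot\xi)\mapsto(\lambda-A(U_*))\dot R-H_*\dot\xi$ is invertible on $\{\dot R_0=0\}\times\R$, because $\ell\cdot H_*\ne0$. Hence the left side is at least $c\varpi$.

The direction $R^\circ$ is constant along each profile, that is, $\pi R^\circ_\omega R^\circ+\pi\xi^\circ R^\circ_\pi=0$. Therefore $|\partial_xR^\circ|\le C(e_Y+P'+\bar b)+o(1)\varpi$. Since $Z=K*R^\circ+K*(R-R^\circ)$, we have $|Z_x|+|Z_{xx}|\le C\K(|\partial_xR^\circ|+\varpi)$. Taking norms and absorbing the $o(1)$ terms,
\begin{equation}\label{close}
\|e\|_p^2+\|\varpi\|_p^2\le C\Big(\|e_Y\|_p^2+\|\bar z\|_p^2+\int pj\Big).
\end{equation}

\emph{Step 4: dissipation.} Multiply the first component of \eqref{mom} by $\sigma-\lambda=O(\tau)$. Since $\sigma=Y-Y_{xx}$, we have $\int(\sigma-\lambda)\Phi^\sigma_x=-\int(Y_x\Phi^\sigma+Y_{xx}\Phi_x^\sigma)$. By \eqref{Phi}, the main part of this expression is
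\[
-\mu\tau\int p\,(Y_x^2+Y_{xx}^2+\xi Y_xY_{xx})\le-\tfrac34\mu\tau\|e_Y\|_p^2.
\]
Consequently
\[
\frac d{dt}\frac12\|\sigma-\lambda\|_p^2\le-\tfrac34\mu\tau\|e_Y\|_p^2+C\|e\|_p\big(\tau^2\|e\|_p+\|\bar z\|_p+\|\bar m\|_p\big)+C\tau\int pj.
\]
Next, $Dz=-z-DH$ and $Dz_x=-(1+X_x)z_x-(DH)_x$, where $H=H(\omega^\flat,\pi,Y)$. The derivatives of the function $H$ are $O(\tau)$. By \eqref{Dg} and $\bar z\le C\tau^2$,
\[
\frac d{dt}\frac12\|\bar z\|_p^2\le-\tfrac12\|\bar z\|_p^2+C\tau^4\|e\|_p^2+C\|\bar m\|_p^2+C\tau^3\int pj.
\]
We add $\tau^{-2}$ times this inequality to the previous one, and use \eqref{close} and Young's inequality. Put
\[
\mathfrak d=\sum p\,(\tau e^2+\tau^{-2}\bar z^2),\qquad\mathfrak b=\sum p\,(P'+\bar b+\bar m^2).
\]
The initial value of the functional is $O(\tau^2\mathfrak m)$. For small $\tau$ we conclude that
\begin{equation}\label{diss}
\iint\mathfrak d\le C\tau^2\mathfrak m+C_\tau\iint\mathfrak b.
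\end{equation}

\emph{Step 5: total mass.} By \eqref{sys},
\[
b_t=\Gamma*K*b-b+\sum\iota\big(\Phi^R_x-pDR-QR\big).
\]
Replace $QR$ by $Qr+O(\tau\bar Q)$. In $\sum\iota Qr$ the terms $pp^\dagger$ cancel, and the first terms of $S$ add up to $\Gamma*K*b$. With \eqref{mom} and \eqref{Phi} we obtain
\begin{equation}\label{beq}
|b_t+b|\le C\mathfrak d+C\tau^{-3/2}\,\Gamma*\mathfrak d+C\tau\sum\bar Q+C_\tau\mathfrak b.
\end{equation}

By Lemma \ref{inter}, the product of two densities of different families has integral at most $C\mathfrak m^2$. Also $\iint pp^\dagger\le\delta^{1/2}\mathfrak m$. Together with \eqref{mhyp}, this gives $\iint\mathfrak b\le o(1)(\mathfrak m+\iint|b|)$. From \eqref{diss}, \eqref{beq} and the definition of $S$ we now get
\[
\sup_t\int|b|+\iint|b|\le C\delta+C\tau^{1/2}\mathfrak m,\qquad\mathfrak m\le C\delta+C\iint|b|+C\tau^{1/2}\mathfrak m.
\]
For small $\tau$, all these quantities are therefore at most $C\delta$. This fixes $\tau$.

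The right side of \eqref{beq} is at most $C\tau\|b\|_\infty+C_\tau\delta$, so $\|b\|_\infty\le C_\tau\delta$. Furthermore $\int|\nabla\omega|\,dx\le C\delta$. The mean value of $\omega$ thus moves by at most $C\delta t_*/L$, and $|\omega-U_*|\le C\delta$. This closes \eqref{boot}. Finally, \eqref{glob} and \eqref{dom} hold with
\[
\mathfrak a=\sum\sqrt p\,\K(e+\bar z+\varpi+\bar m),\qquad J=\bar b+|b_t|+\sum(\bar Q+p\,\K j),
\]
by \eqref{Dg}, \eqref{close}, \eqref{diss} and \eqref{beq}.
\end{proof}

\section{\bf Consistent form}
From now on constants may depend on $\tau$, except those in terms written $O(\tau)$. We superpose the six profiles:
\[
\bar U=\omega+\sum G(\s;0),\qquad\bar U^n=\bar U(t_n).
\]
Let $g^{[n]}(x)$ denote the mean of $g(t,x)$ over $t_{n-1}<t<t_n$. Proposition \ref{ref} gives
\begin{equation}\label{Ub}
|\bar U-\omega|\le CP,\qquad|\nabla\bar U|\le C(P+J),\qquad|\bar U^{n-1}_x|\le C(P+J)^{[n]}.
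\end{equation}
For the last bound we used $|\bar U_x|\le C(P+|b|)$, $D\log p\ge-C$ and $|b|+|b_t|\le J$. In particular,
\begin{equation}\label{osc}
|\bar U^n(x)-\bar U^{n-1}(x-y)|\le Ce^{|y|}\,\K(P+J)^{[n]}(x).
\end{equation}

\begin{theorem}\label{cons}
After enlarging $\mathfrak a$ and $J$, while preserving \eqref{glob}, we have
\[
\bar U^n=\av{\psi\,\T\M(\bar U^{n-1})}+\mathcal R^n,\qquad
\mathcal R^n=-\tau\sum\big(m\pi\,(r+O(\tau))\big)^{[n]}+O\big(E^{[n]}+\dt^2\big).
\]
\end{theorem}
\begin{proof}
By \eqref{sys} and \eqref{dom},
\[
\big|\omega_x-\textstyle\sum\pi R^\circ\big|+\big|\omega_t+\sum X\pi R^\circ\big|+|\pi_x-\pi\xi^\circ|+|\pi_t+X\pi\xi^\circ|\le CE.
\]
Fix $x'$ and $t'\in\{t_{n-1},t_n\}$. For $t_{n-1}\le t\le t_n$, consider the value at $(t',x')$ predicted by the waves present at $(t,x)$:
\[
\Xi(t,x)=\omega+\sum G\big(\s;\,x'-x-X(t'-t)\big).
\]
Then $\Xi(t',x')=\bar U(t',x')$. By \eqref{inv},
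\begin{align*}
\Xi_x&=\omega_x-\sum\pi R^\circ\\
&\quad+\sum\big[G_\omega(\omega_x-\pi R^\circ)+G_\pi(\pi_x-\pi\xi^\circ)+G_\sigma Y_x-(t'-t)X_xG_y\big],\\
\Xi_t&=\omega_t+\sum X\pi R^\circ\\
&\quad+\sum\big[G_\omega(\omega_t+X\pi R^\circ)+G_\pi(\pi_t+X\pi\xi^\circ)+G_\sigma Y_t-(t'-t)X_tG_y\big].
\end{align*}
By \eqref{Gb} and \eqref{dom}, both derivatives are $O(e^{|x-x'|/\tau}E)$. Integrating first in time and then in space,
\[
|\bar U(t',x')-\Xi(t,x)|\le CE^{[n]}(x')+Ce^{|x-x'|/\tau}\Big|\int_x^{x'}E(t,y)\,dy\Big|.
\]

We apply this with $(t',x')=(t_{n-1},x-\tau v_1)$ inside $\mathcal P_\tau$. The increment of $\M^\sharp$ from $\omega$ to $\omega+\sum G$ is the sum of the six separate increments, up to products of two different $G$. After integration in $v$, these products contribute $O(\sum pP')$. Each separate increment belongs to an exact travelling wave with speed $Y$. Putting $y_0=X(t-t_{n-1})$ and evaluating all fields at $(t,x)$, we get
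\[
(\mathcal P_\tau\bar U^{n-1})(x)=\omega+\sum G(\s;y_0-\tau Y)+O\big(\K E^{[n]}+\K E(t)\big).
\]
The choice $(t',x')=(t_n,x)$ gives
\[
\bar U^n(x)=\omega+\sum G(\s;y_0-\tau X)+O(E^{[n]}).
\]
For $y=O(\tau)$, \eqref{inv} gives $G_y=\pi(r+O(\tau))$, because $\xi^\circ$ is bounded independently of $\tau$ and $G_\pi=O(\tau)$. We subtract the two identities and average over $t$. This produces the main term of $\mathcal R^n$, with error $O(\K E^{[n]})$.

It remains to replace $\mathcal P_\tau$ by its discrete version. Interpolation changes $\M(\bar U^{n-1}(x-\tau v_1))$ by at most a Gaussian times $\int_{|y-\tau v_1|\le\varsigma}|\bar U_x^{n-1}(x-y)|\,dy$. The Riemann sum of $\psi[\M(\bar U^{n-1}(x-\tau v_1))-\M(\bar U^{n-1}(x))]$ has error $O(\Delta v\,K*|\bar U^{n-1}_x|+\dt^2)$. By \eqref{quad}, \eqref{mesh2} and \eqref{Ub}, the total discretization error is
\[
O\big(\dt^{1/2}\K(P+J)^{[n]}+\dt^2\big).
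\]
Finally, $\K P\le CP$, $\iint\dt\,P\le C\delta$, and $K*(\sqrt P\,\mathfrak a)\le\sqrt P\,(e^{-|x|/2}*\mathfrak a)$. So all the errors have the stated form.
\end{proof}

\section{\bf Proof of the main result}
We first choose the steering and estimate the remainder. For a given $N$ with $t_N\le T_fL$, put $u^n=U^n-\bar U^n$ for $0\le n\le N$, and $u^n=0$ otherwise. Define
\begin{align*}
\N_N^2=\delta&+\max_n\|u^n\|^2+\sum_n\|u^n-u^{n-1}\|^2\\
&+\sup_{|y|\le1}\sum_n\|u^n(\cdot+y)-u^n\|^2+\sum_{n=1}^N\int P^{[n]}|u^n|^2.
\end{align*}
Let $\tilde u$ be piecewise linear in $t$, with $\tilde u(t_n)=\varphi*u^{n-1}$. For a large constant $\gamma$, to be fixed before $\delta_*$, we steer the species $(i,\iota)$ by
\begin{equation}\label{steer}
m=-\gamma\,\iota\,\ell_i\cdot\tilde u.
\end{equation}
On $[0,t_N]$ this involves only $u^0,\dots,u^{N-1}$, so the construction can proceed by induction on $N$.

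By \eqref{data}, $\N_0\le C\sqrt\delta$. Assume that
\begin{equation}\label{ind}
\N_{N-1}\le\delta^{1/3},\qquad\|U^n-U_*\|_\infty\le\delta^{1/4}\quad(n<N).
\end{equation}
Then \eqref{mhyp} holds for small $\delta$, and Proposition \ref{ref} defines $\bar U$ on $[0,t_N]$. We abbreviate
\[
\N=\N_N,\qquad\M^n=\M(U^n),\qquad\bar\M^n=\M(\bar U^n),\qquad\mathcal X=\iint P|\tilde u|^2.
\]
Let $u(t)=u^n$ for $t_{n-1}<t\le t_n$. The definitions and $P\le C\delta$ give
\begin{equation}\label{til}
\begin{gathered}
\sup_t\|\tilde u\|_{H^1}+\|\nabla\tilde u\|_{L^2_{t,x}}+\|u-\tilde u\|_{L^2_{t,x}}+\mathcal X^{1/2}\le C\N,\\
\iint P|u|^2\le2\mathcal X+C\delta\N^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{mem}
For $1\le n\le N$ we have $U^n=\av{\psi\T\M^{n-1}}+g^n$, with $\sum_n\|g^n\|\le C\sqrt\delta$. Moreover, $\|U^n-U_*\|_\infty\le C\N_{N-1}$ and $\N\le C\N_{N-1}$.
\end{lemma}
\begin{proof}
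By \eqref{scheme} and \eqref{quad},
\[
g^n=\theta\av{\psi(\T-1)(\T f^{n-1}-\M^{n-1})}+O(\dt^2).
\]
Let $a_n=\av{|\psi|\,\|(\T-1)f^n\|}$, and define $a_n'$ in the same way from $\M^n$. Then $a_n\le\theta a_{n-1}+a'_{n-1}$. By \eqref{data}, $a_0\le C\delta$. By \eqref{Ub}, $\sum_{n<N}a_n'\le C(N\delta+N^{1/2}\N_{N-1})$. Since $\theta\le\dt\le\delta$ and $N+L\le C/\dt$, the bound on $\sum\|g^n\|$ follows. Also $\av{|\psi|\,\|f^n\|_\infty}\le C$, so $|g^n|\le C\dt$.

Since $\tau\Delta v\le\varsigma$, each grid point $y$ has weight $\av{e^{-c|v|^2}\nu_v(\{y\})}\le C\varsigma K(y)$. As $U^{n-1}$ is constant on cells,
\[
|U^n-U_*|\le CK*|U^{n-1}-U_*|+C\dt\le C(\delta+\|u^{n-1}\|).
\]
Finally,
\begin{equation}\label{ueq}
u^n=\av{\psi\,\T(\M^{n-1}-\bar\M^{n-1})}+g^n-\mathcal R^n,
\end{equation}
and $\|\mathcal R^n\|\le C\delta$ by \eqref{osc} and \eqref{quad}. Hence $\|u^N\|\le C\N_{N-1}$, which gives the last claim.
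\end{proof}

Let $\mathfrak h(a|a')=a\log(a/a')-a+a'$ and $w^n=\nabla\eta(U^n)-\nabla\eta(\bar U^n)$. Then $\M^n=\bar\M^ne^{w^n\cdot\psi}$. The relative entropy and its dissipation are
\begin{align*}
\mathcal H^n(x)&=\av{\mathfrak h(\M^n|\bar\M^n)},\\
\mathcal D^n(x)&=\Big\langle\int\mathfrak h\big(\M^{n-1}(x-y)\,\big|\,\bar\M^{n-1}(x-y)e^{w^n(x)\cdot\psi}\big)\,\nu_v(dy)\Big\rangle.
\end{align*}
The quantities $\mathcal H^n$, $|w^n|^2$ and $|u^n|^2$ are comparable.

\begin{lemma}\label{coer}
$\N^2\le C\big(\delta+\max_n\|u^n\|^2+\sum_{n=1}^N\int\mathcal D^n+\mathcal X\big)$.
\end{lemma}
\begin{proof}
Let $\av{\cdot}_1$ be the velocity sum restricted to $[-1,1]^d$, and extend $w^n$ by zero to $n\in\mathbb Z$. Then
\[
\sum_{n\in\mathbb Z}\int\Big\langle\int\big|(w^{n-1}(x-y)-w^n(x))\cdot\psi\big|^2\nu_v(dy)\Big\rangle_1dx\le C\max_n\|u^n\|^2+C\sum_{n=1}^N\int\mathcal D^n.
\]
We take the Fourier transform in $n$ and on each lattice $x+\varsigma\mathbb Z$, with dual variables $\chi$ and $k$. We claim that, for $|\chi|\le4$, $|k|\varsigma\le4$ and $a\in\mathbb C^3$,
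\begin{equation}\label{symb}
\Big\langle|a\cdot\psi|^2\int|e^{-iky}-e^{i\chi}|^2\nu_v(dy)\Big\rangle_1\ge c\big(\chi^2+\min(1,k^2)\big)|a|^2.
\end{equation}
The function $\hat\nu(v_1)=\int e^{-iky}\nu_v(dy)$ is a piecewise linear interpolant of $e^{-ik\tau v_1}$. It has a primitive that is $O(1/|k|)$, and its Lipschitz constant is $O(1/\varsigma)$. So $\av{\hat\nu|a\cdot\psi|^2}_1=O(1/|k|+\Delta v/\varsigma)|a|^2$. By \eqref{mesh2}, this proves \eqref{symb} for $|k|\ge k_0$, with $k_0$ large.

For $|k|\le k_0$ we use Jensen's inequality and $\hat\nu=e^{-ik\tau v_1}+O(k^2\varsigma^2)$. The functions $|a\cdot\psi|^2|e^{-ik\tau v_1}-e^{i\chi}|^2/(\chi^2+k^2)$, with $|a|=1$, are uniformly Lipschitz on the cube. None of them vanishes identically, and neither does any of their limits as $(\chi,k)\to0$. By compactness their integrals are bounded below, and hence so are their Riemann sums. This proves \eqref{symb}.

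By Plancherel's theorem, we now control the differences of $w$ in time and under lattice shifts $|y|\le1$. A difference of $u$ is bounded by the corresponding difference of $w$, plus $|u|$ times that of $\bar U$. By \eqref{osc}, the latter contributes at most $C\delta\N^2$, which is absorbed. For $|y|<\varsigma$ we use $\|U^n(\cdot+y)-U^n\|\le\|U^n(\cdot+\varsigma)-U^n\|$ and $\sum_n\varsigma^2\|\bar U^n_x\|^2\le C\delta^2$.
\end{proof}

The steering acts only on the component of $u$ in the family of the steered wave. The other two components cross that wave, and we use this to estimate them.

\begin{lemma}\label{trans}
If $p$ belongs to the family $i$ and $k\ne i$, then $\iint p\,(\ell_k\cdot\tilde u)^2\le C_\gamma\sqrt\delta\,\N^2$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\gamma$. We first show that
\begin{equation}\label{pde}
\tilde u_t+\big(F(\bar U+\tilde u)-F(\bar U)+\varrho_1\big)_x=\varrho_2,\qquad\iint\big(|\varrho_1|^2+|\tilde u||\varrho_2|\big)\le C\N^2.
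\end{equation}
For $t_n<t<t_{n+1}$ and $n\ge1$, \eqref{ueq} and \eqref{quad} give
\[
\tau\tilde u_t=\varphi*\Big[\av{\psi(\T-1)(\M^{n-1}-\bar\M^{n-1})}+g^n-\mathcal R^n+O(\dt^2)\Big].
\]
The last three terms form $\tau\varrho_2$. The bound on $\varrho_2$ follows from Lemma \ref{mem}, Theorem \ref{cons} and \eqref{til}, because $\N\ge\sqrt\delta$.

For the first term we use
\[
(\T-1)a=-\partial_x\int\!\!\int_0^ya(x-y')\,dy'\,\nu_v(dy),\qquad\int y\,\nu_v(dy)=\tau v_1.
\]
In the resulting flux we replace the shifted values of $\M^{n-1}-\bar\M^{n-1}$ by $\M(\bar U+\tilde u)-\M(\bar U)$ at $(t,x)$, and apply \eqref{quad}. The error $\varrho_1$ consists of $O(\dt^2)$ and of Gaussian averages of two kinds of terms: differences of $u$, and $|\tilde u|$ times differences of $\bar U$. By \eqref{osc} and \eqref{til}, it is $O(\N)$ in $L^2_{t,x}$. On $(0,t_1)$ we simply take $\varrho_2=\tilde u_t$ and let $\varrho_1$ cancel the flux. This proves \eqref{pde}.

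Let $u_1,u_2,u_3$ be the components of $\tilde u$ in the eigenbasis of $A(\bar U)$, and put $\Omega=\sum_{k\ne l}|u_ku_l|$ and $\mathcal Y=\|\Omega\|_{L^2_{t,x}}$. The $k$-th component of $F(\bar U+\tilde u)-F(\bar U)-A(\bar U)\tilde u$ has the form $\sum_lF_{kl}(\bar U,u_l)+O(\Omega)$, with $F_{kl}=O(u_l^2)$. Multiply the $k$-th component of \eqref{pde} by $2u_k$. Up to terms $O(|\nabla\bar U|\,|\tilde u|(|\tilde u|+|\varrho_1|))$, the following holds. The product $u_k\partial_xF_{kk}$ is the derivative of a quantity $O(|u_k|^3)$. For $l\ne k$, $u_k\partial_xF_{kl}=O(\Omega|\partial_xu_l|)$. The terms $O(\Omega)$ and $\varrho_1$ are integrated by parts. We obtain
\[
\partial_tu_k^2+\partial_x(\lambda_ku_k^2+G_k)=s_k,
\]
where
\[
|G_k|\le C\N u_k^2+C|\tilde u|(|\varrho_1|+\Omega),\qquad\iint|s_k|\le C\N(\N+\mathcal Y).
\]

The Gagliardo--Nirenberg inequality and \eqref{til} give $\iint|\tilde u|^6\le C\N^6$. Lemma \ref{inter}, applied to the pairs $u_k^2,u_l^2$, then yields
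\[
\mathcal Y^2\le C\N^2(\N+\mathcal Y)^2+C\N^3(\N+\mathcal Y).
\]
Since $\N$ is small, $\mathcal Y\le C\N^2$. We apply Lemma \ref{inter} once more, to $u_k^2$ and $p$:
\[
\iint pu_k^2\le C\delta\N^2+C\iint p\,|\tilde u|(|\varrho_1|+\Omega)\le C\sqrt\delta\,\N^2.
\]
As $\ell_k\cdot\tilde u=u_k+O(\delta|\tilde u|)$, the lemma follows.
\end{proof}

\begin{proposition}\label{energy}
If $\gamma$ is large enough and $\delta$ is then small enough, we have $\N\le C\sqrt\delta$.
\end{proposition}
\begin{proof}
Write $w=w^n(x)$. Expanding the logarithms gives
\begin{align*}
\mathcal H^n&=w\cdot\av{\psi\M^n}-\av{\bar\M^n(e^{w\cdot\psi}-1)},\\
\mathcal D^n&=\av{\T\mathfrak h(\M^{n-1}|\bar\M^{n-1})}-w\cdot\av{\psi\T\M^{n-1}}+\av{(\T\bar\M^{n-1})(e^{w\cdot\psi}-1)}.
\end{align*}
We add these identities, separate the linear part of $e^{w\cdot\psi}-1$, and integrate. By \eqref{quad} and \eqref{osc},
\[
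\int(\mathcal H^n+\mathcal D^n-\mathcal H^{n-1})\le\int w^n\cdot\big(g^n-\mathcal R^n+O(\dt^2)\big)+C\int\K(P+J)^{[n]}|u^n|^2.
\]
We sum over $n$. The terms $g^n$, $E^{[n]}$ and $\dt^2$ contribute at most $C\sqrt\delta\,\N$. The last integral contributes at most $C(\mathcal X+\delta)$.

By \eqref{B0}, $w^n\cdot r_i=c_i\,\ell_i\cdot u^n+O(\tau)|u^n|$, with $c_i>0$ independent of $\tau$. By \eqref{steer}, the main term of $\mathcal R^n$ therefore contributes, for each species, the space-time integral of
\[
-\gamma p\,(\ell_i\cdot\tilde u)\big(c_i\,\ell_i\cdot u+O(\tau)|u|\big)\le-c\gamma p|\tilde u|^2+C\gamma p\Big(|u-\tilde u|^2+\sum_{k\ne i}(\ell_k\cdot\tilde u)^2\Big).
\]
Here $\tau$ is taken small enough from the start; this is possible because the constant in $O(\tau)$ does not depend on $\tau$. With Lemma \ref{trans} we arrive at
\[
\max_n\|u^n\|^2+\sum_{n=1}^N\int\mathcal D^n+\gamma\mathcal X\le C\big(\sqrt\delta\,\N+\mathcal X\big)+C_\gamma\sqrt\delta\,\N^2,
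\]
where $C$ does not depend on $\gamma$. Choose $\gamma=C+1$, apply Lemma \ref{coer}, and take $\delta$ small.
\end{proof}

\subsection{\bf Proof of the main theorem}
Proposition \ref{energy} and Lemma \ref{mem} give \eqref{ind} at the next level. Hence $\N\le C\sqrt\delta$ up to the final time. With \eqref{glob} and \eqref{Ub}, this proves \eqref{stab} after undoing the dilation.

It remains to compare $\omega$ with the entropy solution. Add $\sum p|m|$ to $E$. By \eqref{glob}, \eqref{til} and the Cauchy--Schwarz inequality, $\iint E\le C\sqrt L$. From \eqref{defq}, \eqref{sys} and \eqref{dom},
\begin{equation}\label{facts}
\begin{gathered}
\omega_x=\sum\pi R+O(E),\qquad\omega_t=-\sum Y\pi R+O(E),\\
(Y-A(\omega))\pi R=(\pi h)_x+O(E),\qquad p|\nabla Y|+|p_t+Yp_x|+pP'\le CE.
\end{gathered}
\end{equation}
In particular, $\omega_t+F(\omega)_x=-\sum(\pi h)_x+O(E)$.

\emph{Step 1: weak waves.} Let $0<a<1$. Since $p|\xi-\xi^\circ|\le CE$ and $|\partial_x\xi^\circ|\le C(P+|b|+e)$, an integration by parts gives
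\[
\int_{p\le a}p\xi^2\le\int\xi^\circ\,\partial_x\min(p,a)+C\int E\le Ca+C\int E.
\]
From $h=H(\omega^\flat,\pi,Y)+z$ we get $|(\pi h)_x|\le C(p|\xi|+p^2+E)$. Therefore
\begin{equation}\label{weak}
\int_{p\le a}|(\pi h)_x|\,dx\le Ca^{1/2}+Ca^{-1/2}\int E\,dx.
\end{equation}

\emph{Step 2: quiet strips.} Let $\vartheta=L^{-2/33}$. Cut $[0,t_n]$ at times spaced $\vartheta^{-2}$ apart. Choose their offset so that the sum of $\int E\,dx$ over the cutting times is at most $C\sqrt L$. Call a full strip $[s,s']$, with $s'=s+\vartheta^{-2}$, \emph{quiet} if $s'+1\le t_n$ and
\[
\int E(s,x)\,dx+\int_s^{s'+1}\!\!\int E\le\vartheta^6.
\]
There are at most $C\sqrt L\,\vartheta^{-6}$ other strips. On each of them we use the trivial bound
\begin{equation}\label{bad}
\|\omega(s')-\mathsf S_{s'-s}\omega(s)\|_{L^1}\le C\vartheta^{-2}.
\end{equation}

\emph{Step 3: the layers in a quiet strip.} Since $|\xi|\le\frac12$ and $D\log p\ge-C$, we have $pP'\le C\vartheta^6$ at every point of a quiet strip. For each species, consider those components $I$ of $\{x:p(s,x)>\vartheta\}$ on which $p(s,\cdot)$ reaches $\vartheta^{1/2}$. Their total length is $O(\vartheta^{-1})$, their number is $O(\vartheta^{-1/2})$, and each has length at least $10$. Let $\sigma_I$ be a value of $Y(s,\cdot)$ on $I$, and put $I(t)=I+\sigma_I(t-s)$.

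We claim that $p$ changes by less than a factor $2$ along each line of speed $\sigma_I$ issued from $I$. As long as this holds, we have $p\ge\vartheta/2$ on $I(t)$, and \eqref{facts} gives
\begin{equation}\label{layer}
\int_{I(t)}\big(|Y-\sigma_I|+P'\big)\le C\vartheta^4,\qquad\int\!\!\int_{I(t)}\big(|p_t+\sigma_Ip_x|+|\omega_t+\sigma_I\omega_x|\big)\le C\vartheta^2.
\end{equation}
Because $|\xi|\le\frac12$, a change by a factor $2$ at one point would force a change of at least $c\vartheta$ in $L^1(I)$. This contradicts \eqref{layer}. So the claim and \eqref{layer} hold on the whole strip.

Remove from each end of $I$ a piece of length between $1$ and $2$, and let $\Pi_I$ be the parallelogram swept out by what remains. By Fubini's theorem we can arrange that $\int|\omega_t+\sigma_I\omega_x|\,dt\le C\vartheta^2$ along both sides of $\Pi_I$. On these sides $P\le C\vartheta$.

The parallelograms are disjoint. For different species this follows from $pP'\le C\vartheta^6$. If two parallelograms of one species met, the intervals $I(t)$ and $I'(t)$ would overlap on a length at least $1$. Then \eqref{layer} would give $|\sigma_I-\sigma_{I'}|\le C\vartheta^4$, which is too small to create such an overlap in time $\vartheta^{-2}$.

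Outside the parallelograms of its own species, $p\le4\vartheta^{1/2}$. To see this, note that by \eqref{facts} the integral of $(p-\vartheta^{1/2})_+$ over the torus varies by $O(\vartheta^6)$ in the strip. Its part inside each parallelogram varies by $O(\vartheta^2)$, and the part outside vanishes at time $s$. So the part outside stays $O(\vartheta^{3/2})$. An outside point with $p>4\vartheta^{1/2}$ would be at distance more than $1$ from the sides, and would contribute at least $c\vartheta^{1/2}$.

\emph{Step 4: replacing the layers by jumps.} Let $V=\omega$ outside the parallelograms. In the left and right halves of $\Pi_I$, let $V$ be the value of $\omega$ on the corresponding side at the same time. Then $\TV V\le\TV\omega$ and $\|V(t)-\omega(t)\|_{L^1}\le C\vartheta^{-1}$. We use \eqref{weak} with $a=4\vartheta^{1/2}$ outside the parallelograms, and the choice of the sides inside them. Away from the jumps this gives
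\[
\int_s^{s'}\!\!\int|V_t+F(V)_x|\le C\vartheta^{-2}\vartheta^{1/4}.
\]

On $\Pi_I$, by \eqref{facts},
\[
(A(\omega)-\sigma_I)\omega_x=-(\pi h)_x+O\big(E+|Y-\sigma_I|+P'\big).
\]
We integrate this across $\Pi_I$, once as it stands and once against $\nabla\eta(\omega)$. In the second case, integration by parts produces the term
\[
\int p^2\,h\cdot\nabla^2\eta(\omega)R=\tau\int p^2\big(-c_i\mu+O(\tau)\big)\le0.
\]
Hence the jump of $V$ satisfies the hypotheses of Lemma \ref{jump} with $\varepsilon=C\vartheta+C\int_{I(t)\cap\Pi_I}E\,dx$. Summing over the $O(\vartheta^{-1/2})$ jumps,
\[
\sum_I\Delta(V^-,V^+,\sigma_I)\le C\vartheta^{1/3}+C\vartheta^{-2/3}\int E\,dx.
\]
By Theorem \ref{sg}(2), every quiet strip therefore satisfies
\begin{equation}\label{good}
\|\omega(s')-\mathsf S_{s'-s}\omega(s)\|_{L^1}\le C\vartheta^{1/4}(s'-s).
\end{equation}

\emph{Step 5: conclusion.} We add \eqref{bad} and \eqref{good} over all strips, using Theorem \ref{sg}(1):
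\[
\frac1L\|\omega(t_n)-\mathsf S_{t_n}\omega(0)\|_{L^1}\le C\big(\vartheta^{1/4}+L^{-1/2}\vartheta^{-8}\big)\le CL^{-1/66}.
\]
The left side is the $L^1$ error in the original variables, to which we now return. By \eqref{data}, $\|\omega(0)-\av{\psi f^0}\|_{L^1}\le C\dt$. With \eqref{stab} we obtain
\[
\|U^n-\mathsf S_{t_n}U_0\|_{L^1}\le C\Big(\dt^{1/66}+\big\|\av{\psi f^0}-U_0\big\|_{L^1}\Big).
\]
Finally, $f^n-\M(U^{n-1})=\theta(\T f^{n-1}-\M^{n-1})$ is $O(\dt)$ in the norm of \eqref{rate}, and $\mathsf S_tU_0$ is Lipschitz in $t$ with values in $L^1$. This proves \eqref{rate}. \qed

\begin{thebibliography}{99}
\bibitem{BBJ} P. Baiti, A. Bressan, H. K. Jenssen, An instability of the Godunov scheme, Comm. Pure Appl. Math. 59 (2006).
\bibitem{Bi} S. Bianchini, BV solutions of the semidiscrete upwind scheme, Arch. Ration. Mech. Anal. 167 (2003).
\bibitem{BB} S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, Ann. of Math. 161 (2005).
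\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987).
\bibitem{BCRY} S. Boscarino, S.-Y. Cho, G. Russo, S.-B. Yun, High order conservative semi-Lagrangian scheme for the BGK model of the Boltzmann equation, arXiv:1905.03660.
\bibitem{Br} Y. Brenier, Averaged multivalued solutions for scalar conservation laws, SIAM J. Numer. Anal. 21 (1984).
\bibitem{Bbook} A. Bressan, Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem, Oxford University Press, 2000.
\bibitem{BCS} A. Bressan, M. T. Chiri, W. Shen, A posteriori error estimates for numerical solutions to hyperbolic conservation laws, arXiv:2010.00428.
\bibitem{BG} A. Bressan, G. Guerra, Unique solutions to hyperbolic conservation laws with a strictly convex entropy, arXiv:2305.10737.
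\bibitem{BJ} A. Bressan, H. K. Jenssen, On the convergence of Godunov scheme for nonlinear hyperbolic systems, Chinese Ann. Math. Ser. B 21 (2000).
\bibitem{CKV} G. Chen, M.-J. Kang, A. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, preprint (2024).
\bibitem{CPY} S. Y. Cho, S. Park, S.-B. Yun, Convergence of an Eulerian scheme for the Vlasov--Poisson--BGK model, arXiv:2605.07347.
\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.
\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Ration. Mech. Anal. 70 (1979).
\bibitem{DCL} X. Ding, G.-Q. Chen, P. Luo, Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics, Comm. Math. Phys. 121 (1989).
\bibitem{FS} G. Faye, A. Scheel, Center manifolds without a phase space, Trans. Amer. Math. Soc. 370 (2018).
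\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, Comm. Pure Appl. Math. 18 (1965).
\bibitem{KV} M.-J. Kang, A. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math. Soc. 23 (2021).
\bibitem{MR} A. Majda, J. Ralston, Discrete shock profiles for systems of conservation laws, Comm. Pure Appl. Math. 32 (1979).
\bibitem{Pe} B. Perthame, Boltzmann type schemes for gas dynamics and the entropy property, SIAM J. Numer. Anal. 27 (1990).
\bibitem{RF} G. Russo, F. Filbet, Semi-Lagrangian schemes applied to moving boundary problems for the BGK model of rarefied gas dynamics, Kinet. Relat. Models 2 (2009), 231--250.
\bibitem{RSY} G. Russo, P. Santagati, S.-B. Yun, Convergence of a semi-Lagrangian scheme for the BGK model of the Boltzmann equation, SIAM J. Numer. Anal. 50 (2012), 1111--1135.
\bibitem{RY} G. Russo, S.-B. Yun, Convergence of a semi-Lagrangian scheme for the ellipsoidal BGK model of the Boltzmann equation, arXiv:1712.07617.
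\bibitem{VG} A. Vanderbauwhede, S. A. van Gils, Center manifolds and contractions on a scale of Banach spaces, J. Funct. Anal. 72 (1987).
\end{thebibliography}
\end{document}
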